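\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Aff}{\mathrm{Aff}_+(\R)}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}


\begin{document}

\title{Rigidity and flexibility for $C^1$ actions on the interval:\\
a classification for solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We determine which actions of a countable solvable group on the closed interval or the circle are topologically conjugate to $C^1$ actions. For Abelian-by-cyclic groups, this extends the rigidity theorem of Bonatti, Monteverde, Navas and Rivas from hyperbolic matrices to all matrices, and decides which of these groups embed into $\mathrm{Diff}^1_+([0,1])$. The main step holds for arbitrary countable groups: every action of zero entropy is conjugate to a $C^1$ action. This answers questions of Kim, Matte Bon, de la Salle and Triestino, of Navas, and of Bonatti and Farinelli.

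\section{Introduction}

\subsection{General panorama}

Call an action on the closed interval or the circle {\em smoothable} if it is topologically conjugate to an action by $C^1$ diffeomorphisms. Solvable groups have many actions that are not smoothable. After the work of Cantwell and Conlon \cite{CC} and of Guelman and Liousse \cite{GL} on Baumslag-Solitar groups,\footnote{Smooth actions of Baumslag-Solitar groups are also the subject of the recent preprint \cite{GR}, whose full text we have not been able to consult.} Bonatti, Monteverde, Navas and Rivas treated the groups $\Z\ltimes_A H$, where $H\subset\Q^d$ has rank $d$ and $A\in GL_d(\Q)$ has no eigenvalue of modulus $1$. They proved that every $C^1$ action of such a group on $[0,1]$ without interior global fixed points is conjugate to an affine action \cite[Theorem 1.3]{BMNR}. They also gave counter-examples for irreducible, non-hyperbolic matrices.

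The strongest later result we know of is due to Brum, Matte Bon, Rivas and Triestino.

\begin{thm}[{\cite[Theorem A]{BMRT}}]\label{bmrt}
Let a finitely-generated, virtually solvable group act by $C^1$ diffeomorphisms of $[0,1]$ without global fixed points in $(0,1)$. Then the action on $(0,1)$ is semiconjugate to an affine action on $\R$ without global fixed points. If the latter has non-Abelian image, the semiconjugacy is a conjugacy.
\end{thm}

This condition is not sufficient for smoothability. When the affine action is Abelian, it says nothing about the intervals collapsed by the semiconjugacy, and these may carry almost all of the dynamics. For instance, both the non-smoothable actions of \cite[\S 4.1]{BMNR} and the $C^1$ actions of \cite[\S 5]{BMNR} are semiconjugate to an action by integer translations.

Sufficient conditions go back to the constructions of Pixton \cite{pixton} and Tsuboi \cite{tsuboi}. Parkhe \cite{parkhe} showed that actions of finitely-generated nilpotent groups are smoothable. It is suggested in \cite[\S 1.1]{BMNR} that the same should hold when the orbits have uniformly subexponential growth. Kim, Matte Bon, de la Salle and Triestino \cite{KMST} proved that actions with orbits of subexponential growth become $C^1$ after blowing up orbits. They left open whether a conjugacy exists, even for groups of subexponential growth. In any case, growth of orbits cannot give a characterization, since the $C^1$ examples of \cite[\S 5]{BMNR} may have orbits of exponential growth.

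We close the gap between the necessary and the sufficient conditions by counting disjoint images of intervals rather than images of points. Throughout, actions preserve orientation and need not be faithful.

\subsection{Statements of results}

Let $G$ be a countable group acting by homeomorphisms on $M=[0,1]$ or $M=\mathrm S^1=\R/\Z$. An interval of the circle is a proper arc, and a {\em segment} is a compact interval with nonempty interior. The letter $S$ always denotes a finite symmetric subset of $G$ containing the identity.

\begin{defi}
For a segment $J$, let $P_S(J,n)$ be the largest number of pairwise disjoint segments among the $g(J)$, $g\in S^n$, and set
$$h_S(J):=\limsup_{n\to\infty}\frac1n\log P_S(J,n).$$
We call $J$ {\em exponential} if $h_S(J)>0$ for some $S$, and {\em resilient} if it contains two disjoint images of itself. The action has {\em zero entropy} if no segment is exponential.
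\end{defi}

Resilient segments are exponential, and so are subsegments of exponential segments.

\begin{defi}
An {\em affine atlas} is a $G$-invariant, possibly empty family $\cA$ of pairwise disjoint open intervals, together with increasing homeomorphisms $\varphi_I\colon I\to\R$ for $I\in\cA$, such that all the maps
$$g_I:=\varphi_{g(I)}\circ g\circ\varphi_I^{-1},\qquad g\in G,\ I\in\cA,$$
are affine. It is {\em asymptotically trivial} if, for each $g\in G$, we have $g_I\to id$ in $\Aff$ as $I\to\infty$, that is, as $I$ leaves every finite subset of $\cA$. (This is automatic if $\cA$ is finite.)
\end{defi}

We say that an open interval is an {\em affine interval} if some subgroup of $G$ preserves it and acts on it, up to conjugacy, as a non-Abelian subgroup of $\Aff$. Here is the classification.

\begin{thm}\label{main}
An action of a countable, virtually solvable group on $M$ is smoothable if and only if it has an asymptotically trivial affine atlas $\cA$ such that every exponential segment is contained in a member of $\cA$. In that case, one can take for $\cA$ the family of all affine intervals.
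\end{thm}

The heart of the matter is the case of an empty atlas, where solvability plays no role.

\begin{thm}\label{zero}
For an action of an arbitrary countable group $G$ on $M$, the following are equivalent:
\begin{itemize}
\item[(i)] it has zero entropy;
\item[(ii)] for all $S$ and $\varepsilon>0$, it is conjugate to an action in which the elements of $S$ are $e^\varepsilon$-Lipschitz;
\item[(iii)] it is conjugate to a $C^1$ action for which there are $\psi_k\in\mathrm{Diff}^1_+(M)$ with $D(\psi_kg\psi_k^{-1})\to1$ uniformly, for every $g\in G$;
\item[(iv)] it is smoothable and has no resilient segment.
\end{itemize}
\end{thm}

The implication (iv)$\Rightarrow$(i) is Hurder's theorem \cite{hurder}, and we include a proof of the local form that we need. The new implication is (i)$\Rightarrow$(iii). Theorem \ref{main} itself is the conjunction of the next two propositions.

\begin{prop}\label{sufficient}
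If an action of a countable group on $M$ has an asymptotically trivial affine atlas such that every exponential segment lies in one of its members, then it is smoothable.
\end{prop}

\begin{prop}\label{necessary}
For a $C^1$ action of a countable, virtually solvable group on $M$, every exponential segment lies in an affine interval. Moreover, the affine intervals, with suitable charts, form an asymptotically trivial affine atlas.
\end{prop}

We now return to the groups of \cite{BMNR}, with no assumption on the eigenvalues. Let $A\in GL_d(\Q)$, let $H\subset\Q^d$ be a subgroup of rank $d$ with $A(H)=H$, and let $G=\Z\ltimes_AH$. Consider the $A$-invariant splitting $\Q^d=V_0\oplus V_1$ in which all eigenvalues on $V_0$, and none on $V_1$, are roots of unity. Put $N:=H\cap V_1$. A homomorphism $N\to\R$ is {\em neutral} if it extends to a linear form on $\R^d$ that vanishes on the stable and unstable subspaces of $A$.

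\begin{thm}\label{abc}
An action of $\Z\ltimes_AH$ on $[0,1]$ without global fixed points in $(0,1)$ is smoothable if and only if one of the following holds:
\begin{itemize}
\item[(a)] the action on $(0,1)$ is conjugate to an affine action;
\item[(b)] on each component $I$ of $[0,1]\setminus\Fix(N)$, the action of $N$ is conjugate to an action by translations $b\colon x\mapsto x+\tau_I(b)$, with $\tau_I$ neutral.
\end{itemize}
\end{thm}

If $A$ is hyperbolic, then $N=H$ and only the zero homomorphism is neutral. So $H$ acts trivially in case (b), and we recover \cite[Theorem 1.3]{BMNR}.

\begin{cor}\label{embed}
The group $\Z\ltimes_AH$ embeds into $\mathrm{Diff}^1_+([0,1])$ if and only if every $\Q$-irreducible factor of the minimal polynomial of $A$ either has a root of modulus $1$, or has multiplicity one and a positive real root.
\end{cor}

\subsection{Some comments and examples}

Theorem \ref{zero} settles three questions. First, $P_S(J,n)\le|S^n(x)|$ for $x\in J$, so every action with orbits of subexponential growth is smoothable. This confirms the suggestion of \cite{BMNR} and answers the question in \cite[\S 1]{KMST}. Second, Navas \cite{navas} asked whether a $C^1$ action without resilient orbits has conjugates whose generators are arbitrarily close to isometries, in the Lipschitz or even the $C^1$ sense. By (iv)$\Rightarrow$(iii), it does. Third, on the interval, (iii) means being conjugate to a group that is $C^1$-close to the identity in the sense of Bonatti and Farinelli. Thus (i)$\Leftrightarrow$(iii) answers \cite[Question 2]{BF} for countable groups.

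\begin{rem}
Zero entropy means that every finitely-generated subgroup has zero entropy in the sense of Ghys, Langevin and Walczak \cite{GLW}. Indeed, disjoint segments $g(J)$, $g\in S^n$, give $(n,|J|/2)$-separated images of the midpoint of $J$. Conversely, between two consecutive points of an $(n,\eta)$-separated set lies an image under $S^n$ of one of finitely many segments depending only on $\eta$.
\end{rem}

\begin{rem}
Infinite atlases do occur. Let $\Z$ shift a sequence of consecutive intervals filling $(0,1)$, and let $BS(1,2)$ act in the standard affine way, either on one of them or simultaneously on all of them. We get actions of $BS(1,2)\wr\Z$ and $BS(1,2)\times\Z$ with the same affine intervals. The first is smoothable. The second is not, because one element has slope $2$ on all these intervals.
\end{rem}

\begin{rem}
Neither hypothesis of Theorem \ref{main} can be dropped. The projective action of $PSL_2(\Z)$ is smooth and has resilient segments, but it is minimal, so its only atlas is empty. The unrestricted product of infinitely many cyclic groups with disjoint supports has zero entropy, but in any coordinate it contains a non-Lipschitz map.
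\end{rem}

\section{On actions of zero entropy}\label{s:zero}

We start with some reductions. By the Muller-Tsuboi trick (see \cite[\S 4.1]{BMNR}), every $C^1$ action on $[0,1]$ is conjugate to a $C^1$ action in which all derivatives at the endpoints equal $1$. Gluing the endpoints, we may therefore view actions on $[0,1]$ as actions on the circle with a marked global fixed point. Such a point lies in no exponential segment and in no affine interval. Accordingly, {\em we assume that $M=\mathrm S^1$ in \S\S\ref{s:zero}--\ref{s:nec}}.

We will use two elementary facts about finite families of segments.
\begin{itemize}
\item[(F1)] If at most $P$ of them are pairwise disjoint, then some set of $P+1$ points meets them all. (Cut the circle at a point, and treat the remaining segments greedily from left to right.)
\item[(F2)] If $k$ segments are cyclically ordered so that only neighbors can meet, then at least $k/3$ of them are pairwise disjoint.
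\end{itemize}
By (F2), if $\cA$ is an atlas as in Proposition \ref{sufficient} and $I\in\cA$, then
\begin{equation}\label{orbit}
\#\{g(I):g\in S^n\}=e^{o(n)}\quad\text{for every }S.
\end{equation}
Indeed, $\overline I$ is either the whole circle or a segment that is not exponential.

Let $\cP$ be the set of probability measures on the circle with full support and no atoms. Each $\mu\in\cP$ is the Lebesgue measure in a suitable coordinate. If $\mu(g(E))=\int_Ew_g\,d\mu$ for all Borel sets $E$, with $w_g$ continuous and positive, then in this coordinate $g$ is a $C^1$ diffeomorphism with derivative $w_g$. Our task is to construct such a measure.

\subsection{Almost invariant measures}

A measure $\nu$ on a $G$-space is {\em $(S,\varepsilon)$-invariant} if $\nu(s(E))\le e^\varepsilon\nu(E)$ for all $s\in S$ and all Borel sets $E$. For probability measures on the circle, this property passes to weak limits.

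Recall that a group of homeomorphisms of an open interval has {\em no crossed elements} if, whenever $W$ is a component of the complement of $\Fix(f)$ for some element $f$, no element sends an endpoint of $W$ into $W$. A finitely-generated group with no crossed elements preserves a nonzero Radon measure. This goes back to Solodov and Beklaryan; see \cite[\S 2.2.5]{book}.

\begin{lem}\label{haar}
If there is no resilient segment, then for each segment $J$ there is a $G$-invariant Borel measure $m$ on the circle, possibly infinite, with $m(J)=1$.
\end{lem}

\begin{proof}
Let $\tilde G$ be the group of all lifts to $\R$ of the elements of $G$. It has no crossed elements. Indeed, suppose that $g$ sends an endpoint $u$ of a component $W$ of $\R\setminus\Fix(f)$ into $W$. Take a segment $B\subset W\cup\{u\}$ containing $u$, with $g(u)$ in its interior. Then $|B|<1$, and for a suitable $n\in\Z$ the segments $f^n(B)$ and $gf^n(B)$ are disjoint and contained in $B$, contrary to the hypothesis. It follows also that every image of such a component $W$ is equal to $W$ or disjoint from it.

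Identify $J$ with one of its lifts, and let $K$ be the group generated by $\Sigma:=\{g\in\tilde G:g(J)\cap J\ne\emptyset\}$. It suffices to find a $K$-invariant measure giving $J$ finite positive mass. Its restriction to $J$, viewed on the circle, then gives equal mass to $E$ and $g(E)$ whenever $g\in G$ and both sets lie in $J$. So it extends to an invariant measure on $G(J)$, which is a countable disjoint union of images of Borel subsets of $J$.

If $K$ fixes a point of $J$, take a Dirac mass. Otherwise, some finite set $\Sigma_0\subset\Sigma$ has no common fixed point in $J$. Let $W$ be the component of $\R\setminus\Fix(\Sigma_0)$ containing $J$. The group $\langle\Sigma_0\rangle$ preserves a nonzero Radon measure on $W$, and any element with a fixed point in $W$ fixes the support of this measure pointwise. Hence some $f\in\Sigma_0$ has no fixed point in $W$. By the first paragraph, $\Sigma$ preserves $W$, and so does $K$.

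Each finitely-generated subgroup of $K$ containing $f$ preserves a Radon measure on $W$ giving mass $1$ to the fundamental domains of $f$. A vague limit of these measures is a nonzero $K$-invariant Radon measure on $W$. Finally, $K(J)$ is connected and $f$-invariant, hence equal to $W$. Thus $J$ has positive mass.
\end{proof}

The exponential weights in the next proof are those used, following Deroin, in \cite{navas}.

\begin{lem}\label{almost}
If the action has zero entropy, then for all $S$ and $\varepsilon>0$ there is an $(S,\varepsilon)$-invariant probability measure with full support.
\end{lem}

\begin{proof}
Given a segment $J$, take $m$ from Lemma \ref{haar}. Let $n(x):=\inf\{n\ge0:x\in S^n(J)\}\in[0,\infty]$. The measure $e^{-\varepsilon n(x)}dm(x)$ is $(S,\varepsilon)$-invariant and gives mass $1$ to $J$. A finite union of segments with a common point is covered by two of them, so (F1) gives
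$$m(S^n(J))\le2\big(P_S(J,n)+1\big)=e^{o(n)}.$$
Hence our measure is finite. Normalize it, and take a convex combination with positive coefficients over all segments $J$ with rational endpoints.
\end{proof}

\subsection{From almost invariant measures to continuous derivatives}

In this subsection, the action has zero entropy. The measures of Lemma \ref{almost} for different values of $\varepsilon$ may be mutually singular. We compare them by averaging over short random intervals. The space of open intervals is identified with that of ordered pairs of distinct points.

\begin{lem}\label{nested}
Given $S$ and $\varepsilon>0$, there is a random sequence of open intervals $I_0\supset I_1\supset\cdots$ whose closures almost surely shrink to a point $X$, such that the laws of $X$ and of every $I_n$ are $(S,\varepsilon)$-invariant, and the law of $X$ belongs to $\cP$.
\end{lem}

\begin{proof}
Choose $\varepsilon_n>0$ with $8\sum_{n\ge0}\varepsilon_n\le\varepsilon$, and fully supported $(S,\varepsilon_n)$-invariant probability measures $\lambda_n$. Draw the endpoints of $I_0$ according to $\lambda_0^{\otimes2}$, conditioned on being distinct. Given $I_{n-1}$, draw $(x_1,x_2,x_3,x_4)$ according to $\lambda_n^{\otimes4}$, conditioned on these points lying in $I_{n-1}$ in strictly increasing order. This event has positive probability, by full support. Let $I_n$ be $(x_1,x_2)$ or $(x_3,x_4)$, each with probability $1/2$.

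The law of $I_0$ is $(S,2\varepsilon_0)$-invariant. Since $\lambda_n^{\otimes4}$ is $(S,4\varepsilon_n)$-invariant, the transition probabilities satisfy $p_n(s(I),s(E))\le e^{8\varepsilon_n}p_n(I,E)$ for $s\in S$. By induction, the law of $I_n$ is $(S,8\sum_{j\le n}\varepsilon_j)$-invariant.

The two candidates for $I_n$ have disjoint closures. Hence any given point lies in $\overline{I_n}$ with probability at most $2^{-n}$, and the expected length of $I_n$ is at most $2^{-n}$. Thus $X$ is well defined, and its law has no atoms. This law has full support, because $I_0$ lies in any given open interval with positive probability. It is $(S,\varepsilon)$-invariant, being the weak limit of the laws of the left endpoints of the $I_n$.
\end{proof}

\begin{lem}\label{density}
Let $\nu$ be the law of $X$ in Lemma \ref{nested}, and let $\nu'$ be any fully supported $(S,\varepsilon)$-invariant probability measure. Then $\nu$ is a weak limit of measures $\rho\nu'$, where $\rho$ is continuous, positive, and satisfies
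$$|\log\rho\circ s-\log\rho|\le2\varepsilon\quad\text{for all }s\in S.$$
\end{lem}

\begin{proof}
Let $m_n$ be the law of $I_n$, and define
$$\rho_n(x):=\int\frac{\mathbf 1_I(x)}{\nu'(I)}\,dm_n(I)\in[0,\infty].$$
Then $\rho_n\nu'$ is the law of a point drawn in $I_n$ according to the normalized restriction of $\nu'$. Hence $\rho_n\nu'\to\nu$. The $(S,\varepsilon)$-invariance of $m_n$ and $\nu'$ gives $\rho_n\circ s\le e^{2\varepsilon}\rho_n$ everywhere, for $s\in S$.

As the intervals are open, Fatou's lemma shows that $\rho_n$ is lower semicontinuous. So, given $\delta>0$, there is a continuous function $0\le\phi\le\rho_n$ with $\int(\rho_n-\phi)\,d\nu'<\delta$. Let
$$\rho:=\max\Big\{\delta,\ \sup_{k\ge0}\ \max_{g\in S^k}e^{-2\varepsilon k}\phi\circ g\Big\}.$$
Only finitely many terms can exceed $\delta$, so $\rho$ is continuous. By construction, $\rho\circ s\le e^{2\varepsilon}\rho$ for $s\in S$, and $\phi\le\rho\le\rho_n+\delta$. In particular, $\int|\rho-\rho_n|\,d\nu'\le2\delta$.
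\end{proof}

\begin{proof}[Proof of Theorem \ref{zero}]
Assume (i). Exhaust $G$ by sets $S_1\subset S_2\subset\cdots$, and let $\nu_k\in\cP$ be the law of $X$ given by Lemma \ref{nested} for $(S_k,2^{-k})$. The set $\cP$ is a $G_\delta$ in the compact metrizable space of probability measures, so its weak topology is defined by a complete metric. Fix such a metric.

We construct continuous positive functions $R_k$, starting with $R_1=1$, such that $\mu_k:=R_k\nu_k$ belongs to $\cP$, the distance between $\mu_k$ and $\mu_{k+1}$ is at most $2^{-k}$, and the functions $c_k(g):=\log R_k\circ g-\log R_k$ satisfy
$$\|c_{k+1}(g)-c_k(g)\|_\infty\le2^{1-k}\quad\text{for }g\in S_k.$$
Given $R_k$, apply Lemma \ref{density} to $\nu=\nu_k$ and $\nu'=\nu_{k+1}$, and let $R_{k+1}$ be $R_k\rho$ divided by its $\nu_{k+1}$-integral. As $R_k$ is continuous, $\mu_{k+1}$ tends to $\mu_k$ when $\rho\nu_{k+1}$ tends to $\nu_k$. So a suitable $\rho$ meets all the requirements.

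Now $\mu_k$ converges to some $\mu\in\cP$, and each $c_k(g)$ converges uniformly to a continuous function $c(g)$. For $g\in S_k$ and a positive continuous function $\phi$, the integrals $\int\phi\circ g^{-1}d\mu_k$ and $\int\phi\,e^{c_k(g)}d\mu_k$ agree up to a factor between $\exp(-2^{-k})$ and $\exp(2^{-k})$. In the limit,
$$\int\phi\circ g^{-1}\,d\mu=\int\phi\,e^{c(g)}\,d\mu.$$
Thus, in the coordinate defined by $\mu$, the action is $C^1$ and $Dg=e^{c(g)}$. In this coordinate, let $\psi_k$ fix the origin and have derivative proportional to $1/R_k$. Then $D(\psi_kg\psi_k^{-1})\circ\psi_k=e^{c(g)-c_k(g)}\to1$. This proves (iii).

Clearly (iii) implies (ii). If the elements of $S$ are $e^\varepsilon$-Lipschitz, then $P_S(J,n)\le e^{\varepsilon n}/|J|$, so (ii) implies (i). Conditions (i) and (iii) together give (iv). Finally, (iv) implies (i) by Proposition \ref{local} below, whose proof does not use Theorem \ref{zero}.
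\end{proof}

\section{On actions with an affine atlas}

Here we prove Proposition \ref{sufficient}. We first smooth an auxiliary action from which the affine dynamics has been removed, and then put this dynamics back. The derivatives at the endpoints of the intervals must be matched, as in \cite{pixton,tsuboi}. Two models will serve this purpose.

Let $\chi\colon\R\to(0,1)$ be the increasing diffeomorphism whose derivative is proportional to $1/\big((2+|t|)\log^2(2+|t|)\big)$. For $\gamma(t)=\lambda t+\beta$, put $\hat\gamma:=\chi\gamma\chi^{-1}$. The function
$$D\hat\gamma(\chi(t))=\lambda\,D\chi(\lambda t+\beta)/D\chi(t)$$
extends continuously to $\Aff\times[-\infty,\infty]$, with value $1$ at $t=\pm\infty$. So $\gamma\mapsto\hat\gamma$ is a continuous homomorphism into $\mathrm{Diff}^1_+([0,1])$, and $D\hat\gamma=1$ at the endpoints.

Next, for a pair $\alpha=(\alpha^-,\alpha^+)$ of positive numbers and $u\in[0,1]$, let
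$$f_\alpha(u):=c_\alpha\,u(1-u)+\frac{1-u}{1/\alpha^-+8\sqrt u}+\frac{u}{1/\alpha^++8\sqrt{1-u}},$$
where $c_\alpha$ is chosen so that $\int_0^1f_\alpha=1$. Each fraction has integral at most $1/4$, so $3\le c_\alpha\le6$. The function $f_\alpha$ is continuous and positive, with $f_\alpha(0)=\alpha^-$ and $f_\alpha(1)=\alpha^+$.

\begin{lem}\label{model}
If $\tilde\alpha^\pm/\alpha^\pm\to1$ and $\gamma\to id$, then $f_{\tilde\alpha}(\hat\gamma(u))/f_\alpha(u)\to1$, uniformly in $u$ and $\alpha$.
\end{lem}

\begin{proof}
If $|\log(\tilde\alpha^\pm/\alpha^\pm)|\le\delta$, then replacing $\alpha$ by $\tilde\alpha$ changes each fraction by a factor between $e^{-\delta}$ and $e^\delta$. It therefore changes $c_\alpha$ by at most $3(e^\delta-1)$. If $|\log D\hat\gamma|\le\delta$, then replacing $u$ by $\hat\gamma(u)$ changes $u$ and $1-u$ by factors between $e^{-\delta}$ and $e^\delta$. It therefore changes each of the three terms by a factor between $e^{-2\delta}$ and $e^{2\delta}$.
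\end{proof}

\begin{proof}[Proof of Proposition \ref{sufficient}]
Let $U$ be the union of the members of the atlas $\cA$. For $g\in G$, let $g'$ equal $g$ outside $U$ and $\varphi_{g(I)}^{-1}\circ\varphi_I$ on each $I\in\cA$. This defines a new action by homeomorphisms.

The new action has zero entropy. Indeed, every segment contains a segment $J$ that is either disjoint from $U$ or contained in some $I\in\cA$. In the first case, $g'(J)=g(J)$, and $J$ is not exponential by hypothesis. In the second, $g'(J)$ depends only on $g(I)$, and (\ref{orbit}) applies.

By Theorem \ref{zero}, we may choose the coordinate so that the new action is as in (iii). In particular, each $g'$ is $C^1$ and has derivative $1$ at its fixed points. Let $x_I^-,x_I^+$ be the endpoints of $I\in\cA$. The two cocycles $Dg'(x_I^\pm)\,|I|/|g(I)|$ are trivial on stabilizers. Working orbit by orbit, we can therefore choose pairs $\alpha_I$ with
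\begin{equation}\label{ends}
\frac{\alpha^\pm_{g(I)}}{\alpha^\pm_I}=Dg'(x_I^\pm)\frac{|I|}{|g(I)|}\quad\text{for all }g\in G,\ I\in\cA.
\end{equation}
For fixed $g$, these ratios tend to $1$ as $I\to\infty$, since $|I|\to0$ and $Dg'$ is uniformly continuous.

Let $\mu\in\cP$ be the Lebesgue measure outside $U$ and, on each $I\in\cA$, the pull-back of $|I|f_{\alpha_I}(u)\,du$ by $u=\chi\circ\varphi_I$. For the original action, we have $\mu(g(E))=\int_Ew_g\,d\mu$, where $w_g=Dg'$ outside $U$ and
$$w_g=\frac{|g(I)|}{|I|}\cdot\frac{f_{\alpha_{g(I)}}(\hat g_I(u))}{f_{\alpha_I}(u)}\cdot D\hat g_I(u)\quad\text{on }I.$$
By (\ref{ends}), the difference $w_g-Dg'$ is continuous on each $\overline I$ and vanishes at its endpoints. By Lemma \ref{model} and asymptotic triviality, its supremum norm on $I$ tends to $0$ as $I\to\infty$. Hence $w_g$ is continuous on the circle. It is also positive, so the action is $C^1$ in the coordinate defined by $\mu$.
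\end{proof}

\section{On $C^1$ actions}\label{s:nec}

In this section, $G$ acts by $C^1$ diffeomorphisms, and we prove Proposition \ref{necessary}.

\subsection{Exponential segments come from resilient ones}

The next statement is a local form of Hurder's theorem \cite{hurder}, which is due to Ghys, Langevin and Walczak \cite{GLW} in class $C^2$. It does not require solvability. The choice of contraction times in the proof is that of Pliss' lemma.

\begin{prop}\label{local}
Every exponential segment is contained in a resilient segment.
\end{prop}

\begin{proof}
Fix $S$ and $\theta>0$. Let $L$ be an upper bound for the derivatives of the elements of $S$, and let $\omega$ be a common nondecreasing modulus of continuity for their logarithms. Choose $0<\sigma<1/4$ with $\omega(\sigma)\le\theta/2$, and a finite family $\cB$ of segments of length $\sigma$ whose interiors cover the circle. Write $J\prec B$ if the interior of $B$ contains two disjoint images of $J$. This relation is transitive. We will show that every segment $J$ satisfies
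\begin{equation}\label{climb}
h_S(J)\le\max\big(\{\theta\}\cup\{h_S(B):B\in\cB,\ J\prec B\}\big).
\end{equation}
This suffices. If $h_S(J)>0$, take $\theta<h_S(J)$. Then (\ref{climb}) yields an infinite chain $J\prec B_1\prec B_2\prec\cdots$ in $\cB$, so $B_i\prec B_i$ for some $i$. This $B_i$ is resilient, and one of its images contains $J$.

\medskip
\noindent{\bf Step 1.} {\em There are $\eta>0$ and, for each $n$, a set $\cW_n$ of at least $P_S(J,n)/3$ words in $S$ of length at most $n$, with the following properties. The segments $w(J)$, $w\in\cW_n$, are pairwise disjoint. If $w=s_m\cdots s_1\in\cW_n$, and if some $s_t\cdots s_1(J)$ has length less than $\eta$ and lies in the interior of $B\in\cB$, then $J\prec B$.}

Call $B\in\cB$ {\em bad} if $J\not\prec B$. Let $\Lambda$ be the set of points all of whose neighborhoods contain an image of $J$. This set is invariant, and the interior of a bad segment contains at most one of its points. We distinguish three cases.

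If $J\cap\Lambda$ has at least two points, then no image of $J$ lies in the interior of a bad segment. Any set of words realizing $P_S(J,n)$ will do.

If $J\cap\Lambda=\emptyset$, the same choice works, because the images of $J$ in the interior of a bad segment have lengths bounded from below. Otherwise a sequence of them would shrink to a point of $\Lambda$. As they intersect pairwise, this point would belong to an image of $J$, which is impossible.

Suppose that $J\cap\Lambda=\{x\}$. For each $y\in S^n(x)$, choose a shortest word $w_y$ sending $x$ to $y$. There are at least $P_S(J,n)$ such points $y$, and $w_y(J)\cap\Lambda=\{y\}$. By (F2), at least a third of the segments $w_y(J)$ are pairwise disjoint; let $\cW_n$ consist of the corresponding words. If $u=s_t\cdots s_1$ is an initial part of one of them and $u(J)$ lies in the interior of a bad $B$, then $u$ is a shortest word sending $x$ to the only point of $\Lambda$ in this interior. There are finitely many such words $u$, independently of $n$, and the existence of $\eta$ follows.

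\medskip
\noindent{\bf Step 2.} {\em Counting the words of $\cW_n$.}

Decrease $\eta$ so that $\eta\le|J|$ and every segment of length less than $\eta$ lies in the interior of a member of $\cB$. At most $1/\eta$ words $w\in\cW_n$ have $|w(J)|\ge\eta$. Let $w=s_m\cdots s_1$ be any other word of $\cW_n$, and put $J_t:=s_t\cdots s_1(J)$. Let $t_0$ be the last index with $|J_{t_0}|\ge\eta$, and let $k$ maximize $e^{\theta t}|J_t|$ over $t_0<t\le m$. Then
$$\eta L^{-1}e^{-\theta k}\le|J_k|<\eta,\qquad|J_{k+j}|\le e^{-\theta j}|J_k|\quad(0\le j\le m-k).$$
Choose $B\in\cB$ whose interior contains $J_k$. By Step 1, $J\prec B$. For $B^j:=s_{k+j}\cdots s_{k+1}(B)$, the mean value theorem gives
$$\frac{|B^{j+1}|}{|J_{k+j+1}|}\le e^{\omega(|B^j|)}\frac{|B^j|}{|J_{k+j}|}.$$
Since $\omega(\sigma)\le\theta/2$, induction yields $|B^j|\le\sigma e^{-\theta j/2}$. Applying the same inequality again, we get, for $v:=s_m\cdots s_{k+1}\in S^{n-k}$,
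$$\frac{|v(B)|}{|w(J)|}\le Q:=L\eta^{-1}e^{\theta k}\exp\Big(\sum_{j<n}\omega(\sigma e^{-\theta j/2})\Big)=e^{\theta k+o(n)}.$$

Sort the words according to $k$, to $B$, and to the power $\ell$ of $2$ for which $\ell\le|w(J)|<2\ell$. As $|w(J)|\ge L^{-n}|J|$, there are $O(n^2)$ classes. Within a class, (F1) provides $P_S(B,n-k)+1$ points meeting all the $v(B)$. Each $w(J)\subset v(B)$ lies within distance $2Q\ell$ of one of these points. Since the $w(J)$ are disjoint, the class has at most $4Q(P_S(B,n-k)+1)$ members. Summing over the classes gives (\ref{climb}).
\end{proof}

\subsection{Affine intervals}

For the rest of this section, $G$ is virtually solvable. Recall that a non-Abelian subgroup of $\Aff$ contains two non-commuting homotheties, and that its commutator subgroup is a dense group of translations. In particular, it has no fixed point, and any homeomorphism of $\R$ that conjugates it into $\Aff$ is affine.

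\begin{lem}\label{atlas}
The affine intervals form an affine atlas, and every exponential segment lies in one of them.
\end{lem}

\begin{proof}
Let $Z$ be a connected set. Let $K\subset G$ be generated by finitely many elements, each with a fixed point in $Z$, but with no common fixed point in $Z$. We claim that $Z$ lies in an open interval on which $K$ acts as a non-Abelian affine group. Being amenable, $K$ preserves a probability measure on the circle. Its generators have fixed points, so they fix the support of this measure pointwise. Thus $\Fix(K)\neq\emptyset$, and we may apply Theorem \ref{bmrt} to the component of $\mathrm S^1\setminus\Fix(K)$ containing $Z$. An Abelian affine group without a global fixed point consists of translations. This case is excluded, since the generators have fixed points. The claim follows.

If $f(B)$ and $g(B)$ are disjoint subsegments of a segment $B$, the claim applies to $Z=B$ and $K=\langle f,g\rangle$. With Proposition \ref{local}, this proves the second assertion.

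Now let $I_1,I_2$ be intersecting, possibly equal, affine intervals. For $i=1,2$, take any chart exhibiting $I_i$ as an affine interval, and let $K_i$ be generated by two elements that act as non-commuting homotheties in this chart. The claim gives an interval $I\supset I_1\cup I_2$ on which $\langle K_1,K_2\rangle$ acts affinely. The action of $K_i$ on $I$ is non-Abelian, so it has no fixed point. Hence $I_1=I=I_2$, and the three charts differ by affine maps. Thus the affine intervals are pairwise disjoint, and each carries a canonical affine structure. The group $G$ permutes the intervals together with these structures.
\end{proof}

Denote this atlas by $\cA$, and the stabilizer of $I\in\cA$ by $G_I$. Let $\mu_I$ be the image under $\varphi_I$ of the normalized Lebesgue measure of $I$. The next estimate uses the families of translations of \cite{CC} and \cite[\S\S 4.2--4.3]{BMNR}.

\begin{lem}\label{holder}
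For each $I\in\cA$, there is a constant $C$ such that
$$\mu_I([x,x+\ell])\le C\Big(\frac{\ell}{1+|x|}\Big)^{1/2}\quad\text{for all }x\in\R,\ 0<\ell\le1.$$
\end{lem}

\begin{proof}
The statement is invariant under affine changes of chart. So we may assume that $G_I$ contains $a\colon x\mapsto\lambda x$, with $\lambda\ge2$, and a commutator $b\colon x\mapsto x+1$. Let $\kappa:=\lfloor\lambda\rfloor>\sqrt\lambda$, and choose $\theta>0$ with $\kappa e^{-\theta(\kappa+1)}\ge\sqrt\lambda$.

Derivatives will refer to the metric of the circle. Notice that $Db=1$ at the endpoints of $I$. Choose $T\ge1$ so that, at points of coordinate at least $T$, the functions $\log Da$, $\log Da^{-1}$ and $\log Db$ are within $\theta$ of their values at the right endpoint of $I$.

Suppose that $x\ge T$. Let $p,q\ge0$ be the largest integers with $\ell\le\lambda^{-p}$ and $T\lambda^q\le x$. For digits $d_j\in\{0,\ldots,\kappa-1\}$, the word
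$$a^{-p}\,b^{d_{-p}}\,a\,b^{d_{-p+1}}\,a\cdots a\,b^{d_q}\,a^{-q}$$
acts as the translation by $\sum_{j=-p}^qd_j\lambda^j$. These $\kappa^{p+q+1}$ numbers are $\lambda^{-p}$-separated, so the corresponding images of $[x,x+\ell]$ have disjoint interiors. Each word has at most $(\kappa+1)(p+q+1)$ letters and total exponent zero in $a$. Moreover, all intermediate images of $[x,x+\ell]$ stay in $[T,\infty)$. Its derivative on this interval is therefore at least $e^{-\theta(\kappa+1)(p+q+1)}$. Adding up the lengths of the images, we get
$$\mu_I([x,x+\ell])\le\lambda^{-(p+q+1)/2}\le(\lambda T\ell/x)^{1/2}.$$
Large negative $x$ are treated symmetrically. The remaining bounded range is sent into $[T,\infty)$ by a fixed power of $b$, which is bi-Lipschitz.
\end{proof}

\subsection{Choosing the charts}

To finish the proof of Proposition \ref{necessary}, we make $\cA$ asymptotically trivial by three successive affine changes of the charts. Consider the distortion
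$$\delta(g,I):=\sup_{x,y\in I}\log\frac{Dg(x)}{Dg(y)}.$$
It satisfies $\delta(fg,I)\le\delta(f,g(I))+\delta(g,I)$ and $\delta(g^{-1},g(I))=\delta(g,I)$. For fixed $g$, it tends to $0$ as $I\to\infty$. Moreover,
\begin{equation}\label{compare}
e^{-\delta(g,I)}\mu_I(E)\le\mu_{g(I)}(g_I(E))\le e^{\delta(g,I)}\mu_I(E).
\end{equation}
Choose a base interval in each $G$-orbit of $\cA$, and write $I_0$ for the base interval of the orbit of $I$.

\medskip
\noindent{\bf Step 1: the slopes.} Let $\sigma(g,I)$ be the logarithm of the slope of $g_I$. We will arrange that
\begin{equation}\label{slopes}
|\sigma(g,I)|\le2\delta(g,I)\quad\text{for all }g\in G,\ I\in\cA.
\end{equation}
For $g\in G_I$, this already holds. Indeed, we may assume that $\sigma=\sigma(g,I)<0$. Let $z\in I$ be the fixed point of $g$. Lemma \ref{holder}, applied to the intervals $[\varphi_I(z),\varphi_I(z)+e^{n\sigma}]$, gives $\log Dg(z)\le\sigma/2$. Since $Dg=1$ somewhere in $I$, we get (\ref{slopes}).

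It follows that $\sigma(f,I_0)+2\delta(f,I_0)\ge\sigma(g,I_0)-2\delta(g,I_0)$ whenever $f(I_0)=g(I_0)$. So
$$v(I):=\inf\{\sigma(f,I_0)+2\delta(f,I_0):f(I_0)=I\}$$
is finite. It satisfies $v(g(I))\le v(I)+\sigma(g,I)+2\delta(g,I)$. Together with the same inequality for $g^{-1}$, this gives
$$|\sigma(g,I)+v(I)-v(g(I))|\le2\delta(g,I).$$
Replacing $\varphi_I$ by $e^{-v(I)}\varphi_I$, we obtain (\ref{slopes}).

\medskip
\noindent{\bf Step 2: the origins.} Translate each chart so that $\mu_I([x,x+1])$ attains its maximum $M_I$ at $x=0$. Let $f(I_0)=I$, and write $\gamma:=f_{I_0}$ and $\delta:=\delta(f,I_0)$. By (\ref{slopes}), each of the intervals $\gamma^{\pm1}([0,1])$ is covered by at most $2e^{2\delta}$ unit intervals whose left endpoints it contains.

Applying (\ref{compare}) to $[0,1]$, we deduce that $M_I\ge e^{-3\delta}M_{I_0}/2$. Applying it to $\gamma^{-1}([0,1])$, we then find $x\in\gamma^{-1}([0,1])$ with $\mu_{I_0}([x,x+1])\ge e^{-6\delta}M_{I_0}/4$. By Lemma \ref{holder}, $|x|\le Ce^{12\delta}$. Hence
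$$|f_{I_0}(0)|\le1+e^{2\delta}|x|\le C_0\,e^{14\delta(f,I_0)},$$
where $C$ and $C_0$ depend only on $I_0$. Given $g\in G$, use this bound for both $f$ and $gf$, together with (\ref{slopes}) and $(gf)_{I_0}=g_I\circ f_{I_0}$. Taking the infimum over $f$, we get
\begin{equation}\label{origins}
|g_I(0)|\le2C_0\,e^{14\delta(g,I)+14\Delta(I)},\quad\text{where }\Delta(I):=\inf\{\delta(f,I_0):f(I_0)=I\}.
\end{equation}
Notice that $|\Delta(g(I))-\Delta(I)|\le\delta(g,I)$.

\medskip
\noindent{\bf Step 3: rescaling.} Enumerate $\cA=\{I^1,I^2,\ldots\}$, fix a proper symmetric length function $\|\cdot\|$ on $G$, and let $r(I):=\min\{j+\|f\|:f(I^j)=I\}$. Then $r(I)\to\infty$ as $I\to\infty$, and $|r(g(I))-r(I)|\le\|g\|$. So $R(I):=2C_0e^{14\Delta(I)}r(I)$ satisfies $R(g(I))/R(I)\to1$ for each $g$.

Replace $\varphi_I$ by $\varphi_I/R(I)$. By (\ref{slopes}), the slope of the new $g_I$ tends to $1$. By (\ref{origins}), its value at the origin is bounded in modulus by
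$$e^{14\delta(g,I)}\,\frac{R(I)}{R(g(I))}\cdot\frac1{r(I)},$$
which tends to $0$. This proves Proposition \ref{necessary}, and with it Theorem \ref{main}. \qed

\section{On Abelian-by-cyclic groups}

We use the notation of Theorem \ref{abc}, and let $a$ be the generator of $\Z$, so that $aba^{-1}=Ab$ for $b\in H$.

\subsection{Growth of homomorphisms}

Let $\tau$ be a homomorphism from $N$ to $\R$ or to some $\Q_p$. We say that $\tau$ is {\em expanded} if $\limsup_{|k|\to\infty}|\tau(A^kb)|^{1/|k|}>1$ for some $b\in N$.

\begin{lem}\label{growth}
\begin{itemize}
\item[(1)] A homomorphism $N\to\R$ that is not neutral is expanded.
\item[(2)] A nonzero homomorphism $N\to\Q$ is expanded as a map into $\R$ or into some $\Q_p$.
\item[(3)] If $\tau$ is expanded, then there is $S$ such that, for every $R>0$, the largest size of an $R$-separated subset of $\tau(N\cap S^n)$ is not $e^{o(n)}$.
\end{itemize}
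\end{lem}

\begin{proof}
(1) Extend $\tau$ linearly to $V_1\otimes\R$, which contains the stable and unstable subspaces. If $\tau$ is not expanded, then $|\tau(A^kv)|\le e^{o(|k|)}$ for all $v$ in this space. For unstable $v$, the sequence $\tau(A^kv)$ is an exponential polynomial whose bases all have modulus larger than $1$, so it must vanish. Stable vectors are treated in the same way using $A^{-1}$.

(2) Take $b$ with $\tau(b)\ne0$. The minimal polynomial of the linear recurrent sequence $u_k=\tau(A^kb)$ is nonconstant, rational, and divides the characteristic polynomial of $A|_{V_1}$. By Kronecker's theorem, a nonzero algebraic integer whose conjugates all have modulus at most $1$ is a root of unity. So our polynomial has a root of absolute value larger than $1$, either in $\mathbb C$ or in some $\overline{\Q}_p$. The inverse of this root is a pole of the rational function $\sum_{k\ge0}u_kz^k$. The radius of convergence of this series is thus less than $1$.

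(3) Up to replacing $a$ by $a^{-1}$, there is $b$ such that $u_k:=\tau(A^kb)$ satisfies $\limsup_{k\to+\infty}|u_k|^{1/k}>1$. Let $S:=\{id,a^{\pm1},b^{\pm1}\}$. The recurrence gives $C\ge1$ with $|u_k|\le C\max_{0\le j<k}|u_j|$ for $k\ge d$. We may assume that $R>\max_{0\le j<d}|u_j|$.

For $i\ge1$, let $k_i\ge0$ be the first index with $|u_{k_i}|\ge R(3C)^i$. Then $|u_{k_i}|<CR(3C)^i\le|u_{k_{i+1}}|/3$. Hence the $2^i$ elements $\sum_{j\le i}\epsilon_jA^{k_j}b$, with $\epsilon_j\in\{0,1\}$, have $R$-separated images under $\tau$. They all belong to $S^{2k_i+i}$. Finally, the growth of $u_k$ implies that $k_i/i$ is bounded along a subsequence.
\end{proof}

If $N'$ is a proper subgroup of $N$ and $N/N'$ is torsion-free, then some nonzero homomorphism $N\to\Q$ vanishes on $N'$. So, by (2) and (3),
\begin{equation}\label{cosets}
\text{for some $S$, the size of the image of $N\cap S^n$ in $N/N'$ is not $e^{o(n)}$.}
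\end{equation}

\subsection{The smoothable actions}

\begin{proof}[Proof of Theorem \ref{abc}]
Affine actions are smoothable, by the model $\gamma\mapsto\hat\gamma$. Assume (b). By Theorem \ref{zero}, it suffices to show that the entropy is zero. Every segment contains a segment $J$ lying either in $\Fix(N)$ or in a component $I$ of its complement.

Choose $k\ge1$ so that $A^k$ is unipotent on $V_0$, and put $G':=k\Z\ltimes H$. Then $G'/N$ is nilpotent and has finite index in $G/N$. So $S^n$ meets only polynomially many cosets $gN$. If $J\subset\Fix(N)$, then $g(J)$ depends only on $gN$, and we are done.

Suppose that $J\subset I$. If $f,g\in S^n$ lie in the same coset, then $f^{-1}g\in N\cap S^{2n}$. This element is a sum of at most $2n$ vectors $A^jv$, with $|j|=O(n)$ and $v$ in a fixed finite set. As $\tau_I$ is neutral, $|\tau_I(f^{-1}g)|$ is bounded by a polynomial in $n$. So each coset contributes only polynomially many disjoint images of $J$, and $J$ is not exponential.

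Conversely, suppose that the action is $C^1$, and let $\cA$ be the atlas of Proposition \ref{necessary}.

\medskip
\noindent{\bf Case 1:} $\cA$ contains an interval $I$.

If a nonzero power of an element preserves $I$, then so does the element. Thus $N/(N\cap G_I)$ is torsion-free, and comparing (\ref{orbit}) with (\ref{cosets}) gives $N\subset G_I$. Choose $g\in G'_I:=G'\cap G_I$ with slope $\lambda\ne1$ on $I$.

Suppose that $G'_I\ne G'$. A proper subgroup of a nilpotent group is properly contained in its normalizer, so some $f\in G'\setminus G'_I$ normalizes $G'_I$. The intervals $f^j(I)$ are pairwise distinct and preserved by $g$. The slope of $g$ on $f^j(I)$ is that of $f^{-j}gf^j$ on $I$, and this element differs from $g$ by an element of $H\cap G_I$. Now $H\cap G_I$ acts on $I$ as an Abelian normal subgroup of a non-Abelian affine group, hence by translations. So $g$ has slope $\lambda$ on infinitely many members of $\cA$, contradicting asymptotic triviality.

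Therefore $G'$ preserves $I$, and so does $G$. This means that $I=(0,1)$, and (a) holds.

\medskip
\noindent{\bf Case 2:} $\cA$ is empty, so that the entropy is zero.

Let $I$ be a component of $[0,1]\setminus\Fix(N)$. An Abelian group of finite rank acting on an open interval without global fixed points contains an element without fixed points and preserves a nonzero Radon measure (see \cite[\S 3]{BMNR}). Let $m$ be such a measure for $N$ on $I$. The signed mass $\tau(b):=m([x,b(x)))$ does not depend on $x\in I$, and defines a nonzero homomorphism. For a segment $J\subset I$, the images $b(J)$ and $b'(J)$ are disjoint whenever $|\tau(b)-\tau(b')|>m(J)$. By parts (1) and (3) of Lemma \ref{growth}, $\tau$ is neutral.

By (\ref{cosets}) with $N'=\ker\tau$, no segment $J\subset I$ satisfies $m(J)<|\tau(b)|$ for all $b\notin\ker\tau$. Hence $m$ has full support and $\tau(N)$ is dense. The latter excludes atoms, since the mass of an atom is a lower bound for the nonzero values of $|\tau|$. So the distribution function of $m$ is a homeomorphism $I\to\R$, and it conjugates each $b\in N$ to the translation by $\tau(b)$. Thus (b) holds.
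\end{proof}

\subsection{Faithful actions}

\begin{proof}[Proof of Corollary \ref{embed}]
Suppose that $G$ acts faithfully by $C^1$ diffeomorphisms. Let $p$ be an irreducible factor with no root of modulus $1$, and let $W\subset V_1$ be the corresponding primary component of $\Q^d$. Apply Theorem \ref{abc} to each component of $[0,1]\setminus\Fix(G)$. In case (b), $H\cap W$ acts trivially.

In case (a), $H\cap W$ acts by translations, because each of its elements has a nonzero multiple in $(A-Id)H\subset[G,G]$. The amplitudes extend to a $\Q$-linear map $\tau\colon W\to\R$ with $\tau\circ A=\lambda\tau$, where $\lambda>0$ is the slope of $a$. So $\tau=0$ unless $p(\lambda)=0$, and $\tau$ always vanishes on $p(A)W$. Faithfulness forces $p$ to have a positive root and $p(A)W$ to be zero, as required.

Conversely, assume the condition on the factors. Decompose $\Q^d$ into cyclic modules $V=\Q[t^{\pm1}]/(p^e)$, with $p$ irreducible and $t$ acting as $A$. Then $G$ embeds into the product of the groups $\Z\ltimes V$. By the Muller-Tsuboi trick, finitely many smoothable actions can be placed side by side. So it suffices to give a faithful smoothable action of each $\Z\ltimes V$. If $e=1$ and $p$ has a positive root $\lambda\ne1$, use the affine action of $\Z\ltimes\Q(\lambda)$.

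Otherwise, $p$ has a root $\zeta$ of modulus $1$. Define $\tau\colon V\to\R$ by $\tau(q):=\mathrm{Re}\big(c\,q^{(e-1)}(\zeta)\big)$, where $q^{(e-1)}$ is the derivative of order $e-1$, and $c\in\mathbb C$ is chosen so that $\tau(p^{e-1})\ne0$. As in \cite[\S 5]{BMNR}, identify the lines $\{k\}\times\R$, $k\in\Z$, with consecutive open intervals filling $(0,1)$ up to their endpoints, and set
$$a(k,x):=(k+1,x),\qquad q(k,x):=\big(k,\,x+\tau(t^{-k}q)\big)\quad(q\in V).$$
The kernel of this action is a submodule of $V$ on which $\tau$ vanishes. It is trivial, since every nonzero submodule contains $p^{e-1}$. For each $q$, the sequence $\tau(t^kq)$ grows at most polynomially in $|k|$. So the action satisfies (b), by Lemma \ref{growth}(1), and it is smoothable by Theorem \ref{abc}.
\end{proof}

\begin{small}
\begin{thebibliography}{99}

\bibitem{BF} C.~Bonatti \& \'E.~Farinelli. Centralizers of $C^1$-contractions of the half line. {\em Groups Geom. Dyn.} {\bf 9} (2015). arXiv:1312.7418.

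\bibitem{BMNR} C.~Bonatti, I.~Monteverde, A.~Navas \& C.~Rivas. Rigidity for $C^1$ actions on the interval arising from hyperbolicity I: solvable groups. {\em Math. Z.} {\bf 286} (2017), 919--949. arXiv:1309.5277.

\bibitem{BMRT} J.~Brum, N.~Matte Bon, C.~Rivas \& M.~Triestino. Solvable groups and affine actions on the line. {\em J. \'Ec. polytech. Math.} {\bf 12} (2025). arXiv:2209.00091.

\bibitem{CC} J.~Cantwell \& L.~Conlon. An interesting class of $C^1$ foliations. {\em Topology Appl.} {\bf 126} (2002).

\bibitem{GLW} \'E.~Ghys, R.~Langevin \& P.~Walczak. Entropie g\'eom\'etrique des feuilletages. {\em Acta Math.} {\bf 160} (1988).

\bibitem{GR} F.~G\'omez \& C.~Rivas. Smooth actions of Baumslag-Solitar groups on the interval. arXiv:2611.13171.

\bibitem{GL} N.~Guelman \& I.~Liousse. $C^1$-actions of Baumslag-Solitar groups on $S^1$. {\em Algebr. Geom. Topol.} {\bf 11} (2011), 1701--1707.

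\bibitem{hurder} S.~Hurder. Entropy and dynamics of $C^1$ foliations. Preprint (2000).

\bibitem{KMST} S.-h.~Kim, N.~Matte Bon, M.~de la Salle \& M.~Triestino. Subexponential growth and $C^1$ actions on one-manifolds. arXiv:2410.02614.

\bibitem{book} A.~Navas. {\em Groups of Circle Diffeomorphisms.} University of Chicago Press (2011).

\bibitem{navas} A.~Navas. Sur les rapprochements par conjugaison en dimension 1 et classe $C^1$. {\em Compos. Math.} {\bf 150} (2014). arXiv:1208.4815.

\bibitem{parkhe} K.~Parkhe. Smoothing nilpotent actions on 1-manifolds. arXiv:1403.7781.

\bibitem{pixton} D.~Pixton. Nonsmoothable, unstable group actions. {\em Trans. Amer. Math. Soc.} {\bf 229} (1977).

\bibitem{tsuboi} T.~Tsuboi. Homological and dynamical study on certain groups of Lipschitz homeomorphisms of the circle. {\em J. Math. Soc. Japan} {\bf 47} (1995).

\end{thebibliography}
\end{small}

\end{document}
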